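\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Dh}{D^{1/2}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[A Stable Blowup Law]{A Stable Blowup Law for \\ $u_t+(u^3-(-\Delta)^{1/2}u)_x=0$ in $\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find a stable blowup regime for the mass-critical modified Benjamin--Ono equation and determine its exact law. There is an open set of data in $H^2(\R)$, with the ground state $Q$ in its closure, for which the solution concentrates one copy of $Q$ at a finite point in finite time, and
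$$\|(-\Delta)^{1/4}u(t)\|_{L^2}\sim c\,(T-t)^{-1/3}.$$
The weak limit of the solution at time $T$ has a jump at the blowup point, and the height of this jump determines $c$. No decay or symmetry of the data is assumed.

The spectral input is that the linearized flow around $Q$ has no nonzero embedded eigenvalues. We prove this, without computer assistance, by continuing $Q$ into the complex plane.
\end{abstract}

\section{Introduction}

Ground states of equations with a fractional Laplacian matter largely because of the dynamics that they organize. A basic example in which a ground state drives the formation of singularities is the {\em modified Benjamin--Ono equation}
\begin{equation}\tag{mBO}
u_t=\partial_x(Du-u^3),\qquad D=(-\Delta)^{1/2},
\end{equation}
for real-valued $u=u(t,x)$ with $x\in\R$. It conserves the mass $\int u^2$ and the energy
$$E(u)=\frac12\int|\Dh u|^2-\frac14\int u^4,$$
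and it is invariant under the mass-preserving scaling $u\mapsto\lambda^{-1/2}u(t/\lambda^2,x/\lambda)$. Its solitary wave is $Q(x-t)$, where $Q$ is the ground state of
\begin{equation}\label{eq:Q}
DQ+Q-Q^3=0 .
\end{equation}
Frank and Lenzmann \cite{FrLe} proved that $Q$ is unique and nondegenerate, with the stability and blowup analysis of such equations as a main motivation.

Solutions with less mass than $Q$ are global. The natural question is how solutions with slightly more mass blow up, and in particular which blowup behavior survives perturbations of the data. The closest results for equations of Benjamin--Ono type are the following.
\begin{itemize}
\item Kenig, Martel and Robbiano \cite{KeMaRo} proved blowup in finite or infinite time for the mass-critical equations with dispersion $D^\alpha$, when $\alpha$ is close to $2$.
\item Martel and Pilod \cite{MaPi1} constructed a blowup solution of (mBO) with minimal mass. It is unstable, has the rate $\|\Dh u\|_{L^2}\approx(T-t)^{-1/2}$, and escapes to spatial infinity. They point out that their method should not suffice for the stable blowup, since no virial functional is available.
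\end{itemize}
For the critical generalized KdV equation, which is the local analogue of (mBO), Martel, Merle and Rapha\"el \cite{MMR1} found a regime that is stable in a weighted space. It has the same rate as the minimal mass solution, and the bubble again escapes to infinity. They also showed that slowly decaying tails change the rate \cite{MMR3}. A solution of that equation which blows up at a finite point was constructed in \cite{MaPi2}. For the half-wave equation, which has the same ground state as (mBO), upper bounds on the blowup rate for even data were recently obtained with computer assistance \cite{Pa,KiKwPa}.

In this paper we identify a stable blowup law for (mBO). It differs from the minimal mass law: the bubble stops at a finite point, and the exponent is $1/3$.

We first collect the known facts that we use. Throughout, we write
$$m=\int Q^2,\qquad c_Q=\int Q=\int Q^3,\qquad \Lambda=\tfrac12+x\partial_x,\qquad L=D+1-V,\quad V=3Q^2 .$$

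\begin{prop}\label{prop:known}
The following holds.
\begin{itemize}
\item[(i)] {\bf Cauchy Problem:} Equation (mBO) is locally well-posed in $H^s(\R)$ for $s\ge1/2$. The maximal solution on $[0,T)$ conserves mass and energy, and $T<\infty$ only if $\|\Dh u(t)\|_{L^2}\to\infty$ as $t\to T$.
\item[(ii)] {\bf Ground State:} $Q$ is smooth, even and positive, $Q'<0$ for $x>0$, and $|Q^{(j)}|\lesssim\jb{x}^{-2-j}$. Moreover $\int|\Dh Q|^2=m=\frac12\int Q^4$, and
\begin{equation}\label{eq:GN}
\int g^4\le\frac2m\int|\Dh g|^2\int g^2\qquad\text{for } g\in H^{1/2}(\R).
\end{equation}
\item[(iii)] {\bf Linearization:} $\ker L=\mathrm{span}\{Q'\}$, $L\Lambda Q=-Q$, and for some $c>0$,
\begin{equation}\label{eq:coer}
\jb{g,Lg}\ge c\|g\|_{H^{1/2}}^2-c^{-1}\big(\jb{g,Q}^2+\jb{g,\Lambda Q}^2+\jb{g,Q'}^2\big).
\end{equation}
\end{itemize}
\end{prop}

Part (i) is due to Kenig and Takaoka \cite{KeTa}. For (ii) and (iii), see \cite{We,FrLe} and the summary in \cite[Section 2]{MaPi1}.

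\section{Main Results}

For a scale $\lambda(t)>0$ and a position $z(t)$, we decompose a solution as
\begin{equation}\label{eq:dec}
u(t,x)=\lambda(t)^{-1/2}(Q+\eta)\Big(t,\frac{x-z(t)}{\lambda(t)}\Big).
\end{equation}

\begin{thm}{\bf (Stable Blowup).}\label{thm:main}
There is an open set $\mathcal O\subset H^2(\R)$ with $Q\in\overline{\mathcal O}$ such that every solution of (mBO) with data in $\mathcal O$ blows up at a finite time $T$. Moreover, there are $x_*\in\R$, $a>0$ and $C^1$ functions $\lambda,z$ such that the following holds as $t\to T$.
\begin{itemize}
\item[(i)] {\bf Profile:} In \eqref{eq:dec} we have $\|\Dh\eta(t)\|_{L^2}\to0$.
\item[(ii)] {\bf Rate:} We have
$$\lambda(t)\sim\Big(\frac{6a}{c_Q}(T-t)\Big)^{2/3},\qquad x_*-z(t)\sim\frac{c_Q}{2a}\sqrt{\lambda(t)} .$$
In particular, $\|\Dh u(t)\|_{L^2}\sim\sqrt m\,\big(\frac{6a}{c_Q}(T-t)\big)^{-1/3}$.
\item[(iii)] {\bf Residue:} $u(t)\rightharpoonup u^*$ weakly in $L^2(\R)$, and $u^*(x_*+rx)\to-a\,\mathrm{sgn}\,x$ in the sense of distributions as $r\to0^+$.
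\end{itemize}
\end{thm}

\begin{remarks}{\em
1.) The data are explicit. We show that there is $\delta_*>0$, and for every $M$ some $h_*(M)>0$, such that the conclusions hold for
\begin{equation}\label{eq:data}
u_0(x)=\Big(1+\frac{2c_Q}{m}h\Big)\frac1hQ\Big(\frac x{h^2}\Big)+f_0(x)
\end{equation}
whenever $0<h<h_*(M)$, $\|f_0\|_{L^2}<\delta_*$, $\|f_0\|_{H^2}<M$ and $|f_0(0)+1|<\frac14$. The set $\mathcal O$ consists of these data and their rescalings.

2.) The stability holds in an unweighted space, whereas the stable law in \cite{MMR1} requires decay of the data on the right.

3.) We do not classify all blowup solutions near $Q$. The solution of \cite{MaPi1} shows that other rates occur.}
\end{remarks}

The proof rests on the following spectral fact, which goes beyond nondegeneracy. The continuous spectrum of the generator $\partial_xL$ of the linearized flow is the whole imaginary axis.

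\begin{thm}{\bf (No Embedded Eigenvalues).}\label{thm:spec}
If $\omega\in\R\setminus\{0\}$ and $w\in L^2(\R)$ satisfy $\partial_xLw=i\omega w$, then $w=0$.
\end{thm}

Let us outline the proof of Theorem \ref{thm:spec}. We pass to the dual variable $Lw$, as Martel \cite{Ma} did for generalized KdV equations. His virial weight $-Q'/Q$ is not monotone here, because $Q$ decays algebraically. We instead use a multiplier in Fourier space that is built from $\widehat Q$. Its even part is nonnegative by a ground state representation. Its odd part requires quantitative information on $\widehat Q$. We obtain this by continuing $Q$ to the complex plane, where \eqref{eq:Q} becomes an ordinary differential equation. Continuations of this kind are familiar for Stokes waves; see, e.\,g., \cite{CrTr}.

We next explain Theorem \ref{thm:main}. Combining Theorem \ref{thm:spec} with Kato smoothing, we show that the local energy of $\eta$ is integrable in rescaled time. That the absence of embedded eigenvalues should suffice for such a bound is the point of view of Cuccagna and Maeda \cite{CuMa}. Our argument is by compactness and uses no resolvent estimates.

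Now suppose that the bubble runs into a background of height $-a$. Put $\sigma=\sqrt\lambda$ and $B=\jb{\eta,Q}$, and use $z$ as the time variable. We prove three balance laws:
\begin{itemize}
\item The mean of $u$ is conserved, so the bubble leaves behind a shelf of height $-a-c_Q\sigma_z$.
\item The mass is conserved, so the bubble pays at least for the mass of this shelf.
\item The scale obeys $\sigma_z=-2a/c_Q-4B/(c_Q^2\sigma)$.
\end{itemize}
Together they imply that $B/\sigma^2$ is nonincreasing, while negative energy gives $B\ge0$. Hence $\sigma_z\to-2a/c_Q$. Since $dt=\sigma^2dz$ to leading order, this is the rate in (ii). The shelf then has height $+a$, which gives (iii).

The influence of a background on the scale, and blowup at a finite point, were found for the local equation in \cite{MMR3,MaPi2}. The additional difficulty here is that the bubble acts on the background ahead of it through the tail of $D$. We must therefore show that this background stays regular up to the blowup point.

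\subsection*{Plan of the Paper}
Theorem \ref{thm:spec} is proved in Section \ref{sec:spec}. In Section \ref{sec:led} we derive local energy decay, and in Section \ref{sec:law} we prove Theorem \ref{thm:main}. The Appendix contains the analysis of $Q$ in the complex plane and some commutator identities.

\subsection*{Notation}
We write $\|\cdot\|$ and $\jb{\cdot,\cdot}$ for the norm and inner product of $L^2$, and $\|\cdot\|_p$ for the $L^p$-norm. Further, $\jb x=(1+x^2)^{1/2}$ and $\widehat g(\xi)=\int g(x)e^{-ix\xi}dx$. We often use $\|g\|_3^3+\|g\|\,\|g\|_4^2\lesssim\|g\|^2\|\Dh g\|$.

\section{Absence of Embedded Eigenvalues}\label{sec:spec}

\subsection{The Ground State in Fourier Space}
Let $q=\widehat Q$ and $k=\widehat V/2\pi$, so that $L$ acts in Fourier space as $1+|\xi|-k*$. The next result is proved in Appendix \ref{app:Q}.

\begin{prop}\label{prop:Q}
There are $b\in[0.243,0.307]$ and a measure $\nu\ge0$ on $[b,\infty)$ such that the following holds.
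\begin{itemize}
\item[(i)] $k(\xi)=\frac32e^{-b|\xi|}-\int e^{-t|\xi|}d\nu(t)$, and $\int d\nu\le\frac32\big(1-\frac1{(\pi+2)b}\big)$.
\item[(ii)] We have $q>0$. For $\xi\ge0$, put $r=e^{b\xi}q/q(0)$ and $\theta=-r'/r$. Then $\theta$ is decreasing, $\xi\theta$ is increasing, $\theta(0)=1-b$, and
$$\frac1{2\xi+3/2}\le\theta\le\frac1{2\xi+1/2},\qquad \frac23r^2\le\theta\le\frac9{10}r .$$
\end{itemize}
\end{prop}

In the rest of this section, all integrals and inner products in $\xi,\zeta$ are over $(0,\infty)$. As a multiple of $q*q$, the function $k$ is positive and decreasing in $|\xi|$. By (i), we also have $|k'|\le bk$. The operator $L$ acts on even and odd functions as
$$L_e=1+\xi-k_+,\qquad L_o=1+\xi-k_-,$$
where $k_\pm(\xi,\zeta)=k(\xi-\zeta)\pm k(\xi+\zeta)$ are integral kernels. By (i),
\begin{equation}\label{eq:kminus}
0\le k_-(\xi,\zeta)\le3e^{-b\zeta}\sinh(b\xi)\qquad\text{for }\xi\le\zeta .
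\end{equation}
The equation $LQ'=0$ reads $L_o(\xi q)=0$, and hence
\begin{equation}\label{eq:gsr}
L_o(\xi qg)(\xi)=\int k_-(\xi,\zeta)\,\zeta q(\zeta)\,(g(\xi)-g(\zeta))\,d\zeta .
\end{equation}
In particular, $L_o\ge0$.

\subsection{A Positive Quadratic Form}

\begin{lemma}\label{lem:odd}
Let $W$ be real-valued with $\jb\xi W,\jb\xi W'\in L^2$, $W(0)=0$ and $\jb{W,q}=0$. Then
$$F(W):=2\jb{\theta W-W',L_eW}\ge0.03\,\|W\|^2 .$$
\end{lemma}

\begin{proof}
Let $\|W\|=1$, $x_t=\jb{e^{-t\xi},W}$ and $y_t=\jb{\theta e^{-t\xi},W}$. An integration by parts gives $-2\jb{W',L_eW}=1-2\iint k'(\xi+\zeta)W(\xi)W(\zeta)$. Since $k_+=k_-+2k(\xi+\zeta)$, Proposition \ref{prop:Q}(i) yields
$$F(W)=1+2\jb{\theta W,L_oW}-3x_b(2y_b-bx_b)-\int2x_t(tx_t-2y_t)\,d\nu(t).$$
We estimate the last three terms in turn.

\subsubsection*{Step 1}
We have $2\jb{\theta W,L_oW}=2\jb{\sqrt\theta W,L_o\sqrt\theta W}-\jb{W,JW}$, where $J$ has the kernel $(\sqrt{\theta(\xi)}-\sqrt{\theta(\zeta)})^2k_-$. For $\xi<\zeta$, the monotonicity of $\theta$ and $\xi\theta$ and the bound $\theta\le1/(2\sqrt\xi)$ give
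$$0\le J(\xi,\zeta)\le\frac{3}{2\sqrt\xi}\Big(1-\sqrt{\xi/\zeta}\Big)^2e^{-b\zeta}\sinh(b\xi).$$
Substitute $\xi=v^2\zeta$, integrate in $\zeta$, and use $\frac{1-v}{1-v^4}\le1-v+v^4$. This bounds the Hilbert--Schmidt norm by
$$\|J\|_{\rm HS}^2\le\frac9{4b}\int_0^1\frac{v^3(1-v)^4}{1-v^4}\,dv\le\frac9{4b}\Big(\frac1{280}+\frac1{1320}\Big)=:\alpha_1^2 .$$
Hence $2\jb{\theta W,L_oW}\ge-\alpha_1$.

\subsubsection*{Step 2}
Let $c=0.152$. By Proposition \ref{prop:Q}(ii), we have $-2c\le\theta-\frac9{10}r\le0$. Since $W\perp re^{-b\xi}$, we can write $y_b=\tilde y-cx_b$, where $\tilde y=\jb{(\theta-\frac9{10}r+c)e^{-b\xi},W}$ satisfies $\tilde y^2\le c^2/2b$. Thus
$$3x_b(2y_b-bx_b)\le\frac{3\tilde y^2}{b+2c}\le\frac{3c^2}{2b(b+2c)}=:\alpha_2 .$$

\subsubsection*{Step 3}
Let a bar denote the average with respect to $2te^{-2t\xi}d\xi$. The largest eigenvalue of the rank-two form $2x_t(tx_t-2y_t)$ is
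$$\frac1{2t}\Big(t-2\bar\theta+\big(\overline{(t-2\theta)^2}\big)^{1/2}\Big).$$
Since $\theta^2\le(1-b)\theta$, this is at most $\kappa\ge1$ provided that $1-b\le2\kappa t+\bar\theta$. Jensen's inequality gives $\bar\theta\ge t/(1+3t/2)$. For $t\ge b$, we may therefore take $\kappa=1.2$ in all cases, and $\kappa=1$ if $b\ge0.27$.

\medskip
The quantities $\alpha_1,\alpha_2$ decrease with $b$, and the bound on $\int d\nu$ increases. We obtain the following upper bounds.
$$\begin{array}{c|ccc|c}
&\alpha_1&\alpha_2&\kappa\int d\nu&\text{sum}\\ \hline
0.243\le b\le0.27&0.201&0.261&1.2\cdot0.42&0.966\\
0.27\le b\le0.307&0.190&0.224&0.55&0.964
\end{array}$$
This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:spec}}
By elliptic regularity, $w\in H^\infty$. The function $v=Lw$ satisfies $Lv'=i\omega v$, that is,
$$(\xi+\xi|\xi|-\omega)\widehat v=k*(\xi\widehat v)\qquad\text{on }\R .$$
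Since $V=O(\jb x^{-4})$, the right side is $C^3$, and it and its derivative lie in $L^2(\jb\xi^jd\xi)$ for all $j$. It vanishes at the only zero of the factor on the left, because $\widehat v\in L^2$, and this zero is simple. Hence $\widehat v\in C^1$ and $\jb\xi^j\widehat v,\jb\xi^j\widehat v'\in L^2$ for all $j$.

The equation has real coefficients, so we may assume that $\widehat v$ is real. Let $v_e,v_o$ be the even and odd parts of $\widehat v$, and let $W=\xi v_o$. Then
$$L_o(\xi v_e)=\omega v_o,\qquad L_eW=\omega v_e .$$
The first equation gives $\jb{W,q}=0$. Define $Nv_e=\xi(v_e'+\theta v_e)$. Then
\begin{equation}\label{eq:virial}
2\jb{Nv_e,L_o(\xi v_e)}=2\omega\jb{Nv_e,v_o}=2\omega\jb{v_e,\theta W-W'}=F(W).
\end{equation}

Write $v_e=qg$, so that $Nv_e=\xi q(g'-bg)$. We insert \eqref{eq:gsr}, integrate by parts in $\xi$, and symmetrize in $\xi,\zeta$. Since $q'/q=-b-\theta$, the left side of \eqref{eq:virial} becomes
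$$-\iint\xi\zeta\,q(\xi)q(\zeta)\Big[\Big(\frac1\xi-\theta(\xi)\Big)k_-(\xi,\zeta)-k'(\xi+\zeta)\Big](g(\xi)-g(\zeta))^2\,d\xi\,d\zeta .$$
All integrals converge absolutely, because $\int k(\xi-\zeta)\jb\zeta q(\zeta)d\zeta\lesssim\jb\xi^3q(\xi)$ by Proposition \ref{prop:Q}. The square bracket is nonnegative, so $F(W)\le0$. Lemma \ref{lem:odd} gives $W=0$. Hence $v=0$ and $w=0$. \hfill$\blacksquare$

\section{Local Energy Decay}\label{sec:led}

\subsection{Modulation}
We call an $H^2$-solution {\em $\delta$-close} if $E(u)\le0$ and \eqref{eq:dec} holds on $[0,T)$ with $C^1$ parameters and
$$\jb{\eta,\Lambda Q}=\jb{\eta,Q'}=0,\qquad\|\eta\|_{H^{1/2}}\le\delta .$$
We always assume that $\delta\le\delta_0$, where $\delta_0$ is a small absolute constant. We use the variables $y=(x-z)/\lambda$ and $ds=dt/\lambda^2$, and we put
$$\sigma=\sqrt\lambda,\qquad S=\sigma^{-1}Q(y),\qquad\eps=u-S,\qquad B=\jb{\eta,Q},$$
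$$\cN=\|\jb y^{-1}\eta\|_{H^{1/2}}^2,\qquad\cN_0=\int\jb y^{-5/2}\eta^2\,dy .$$
The conservation laws read $2B+\|\eta\|^2=\|u\|^2-m$ and
\begin{equation}\label{eq:energy}
2B=-2\lambda E+\|\Dh\eta\|^2-\int\Big(V\eta^2+2Q\eta^3+\frac12\eta^4\Big).
\end{equation}
Together with \eqref{eq:coer} they give $\|\eta\|^2_{H^{1/2}}\lesssim|\|u\|^2-m|$, as long as $\eta$ is small and $E\le0$. By the implicit function theorem and continuity, a solution with $E\le0$ is therefore $\delta$-close if a rescaling of its data is close enough to $Q$ in $H^{1/2}$. Note also that \eqref{eq:energy} implies $B\ge-C\cN$.

With $\mu_1=\lambda_s/\lambda$ and $\mu_2=z_s/\lambda-1$, we have
\begin{equation}\label{eq:eta}
\eta_s=\partial_yL\eta+\mu_1\Lambda(Q+\eta)+\mu_2\partial_y(Q+\eta)-\partial_y(3Q\eta^2+\eta^3).
\end{equation}
Testing with $\Lambda Q$ and $Q'$ gives $|\mu_1|+|\mu_2|\lesssim\cN_0^{1/2}$. Let $\Pi$ be the orthogonal projection onto $\{\Lambda Q,Q'\}^\perp$. Testing with $\Pi g$, for a Schwartz function $g$, gives
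\begin{equation}\label{eq:weak}
\frac d{ds}\jb{\eta,g}=-\jb{\eta,L\partial_y\Pi g}+O_g(\delta\cN_0^{1/2}).
\end{equation}

We will need a localized form of coercivity. Fix a smooth $0\le\chi_0\le1$ with support in $[-1,1]$ and $\chi_0=1$ near $0$.

\begin{lemma}\label{lem:coer}
If $\sigma\le1$ and $\chi=\chi_0((x-z)/\sigma)$, then
$$\|\Dh\eta\|^2+\|\chi\eps\|^2+|B|\lesssim\big(2B+\|\chi\eps\|^2\big)_++\sigma .$$
\end{lemma}

\begin{proof}
Let $g=\chi_0(\sigma y)\eta$, so that $\|g\|=\|\chi\eps\|$. By \eqref{eq:B2}, we have $\|\Dh g\|^2\le\|\Dh\eta\|^2+C\sigma$. By \eqref{eq:energy},
$$2B\ge(1-C\delta)\|\Dh\eta\|^2-(1+C\delta)\int V\eta^2 .$$
Replacing $\eta$ by $g$ in $\int V\eta^2$ and in the squared inner products in \eqref{eq:coer} costs $O(\sigma)$. Hence
$$2B+\|g\|^2\ge c(\|\Dh\eta\|^2+\|g\|^2)-CB^2-C\sigma .$$
Since $B^2\lesssim\delta|B|$, the claim follows.
\end{proof}

\subsection{The Decay Estimate}

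\begin{thm}\label{thm:led}
Every $\delta$-close solution satisfies $\int\cN\,ds\lesssim\delta^2$, where the integral is over the whole interval of existence.
\end{thm}

\begin{proof}
We divide the proof into three steps.

\subsubsection*{Step 1: Kato smoothing}
As in \cite{KeMa}, we use the weight $w=A\arctan(y/A)$. Then $w'=\zeta_A^2$ with $\zeta_A=\jb{y/A}^{-1}$. With $\cT_w$ as in Appendix \ref{app:comm}, equation \eqref{eq:eta} gives
\begin{align*}
\frac d{ds}\int w\eta^2={}&-\cT_w(\eta)-\int(1+\mu_2+\mu_1y)w'\eta^2+2\int w\eta\,(\mu_1\Lambda Q+\mu_2Q')\\
&+\int(w'V-wV')\eta^2+\int(4w'Q-2wQ')\eta^3+\frac32\int w'\eta^4 .
\end{align*}
We have $\frac{w(y)-w(y')}{y-y'}\ge\zeta_A(y)\zeta_A(y')$ and $|Dw'|+|\zeta_AD\zeta_A|\lesssim\zeta_A^2/A$. Hence \eqref{eq:B1} and \eqref{eq:B2} yield
$$\cT_w(\eta)\ge2\|\Dh(\zeta_A\eta)\|^2-CA^{-1}\|\zeta_A\eta\|^2 .$$
Since $|w|\lesssim|y|\zeta_A$ and $|y|w'\le A\zeta_A$, the terms containing $\mu_1,\mu_2$ are $O((1+A\delta)\cN_0^{1/2}\|\zeta_A\eta\|)$. The terms containing $V$ are $O(\cN_0)$. The last two terms are $O(\delta\|\zeta_A\eta\|^2_{H^{1/2}})$. So there is $A_0$ such that, on any compact time interval,
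\begin{equation}\label{eq:kato}
\int\|\zeta_A\eta\|_{H^{1/2}}^2\,ds\le C\int\cN_0\,ds+CA\delta^2\qquad\text{for }A_0\le A\le1/\delta,
\end{equation}
with $C$ independent of $A$. It remains to prove that $\int\cN_0\,ds\lesssim\delta^2$.

\subsubsection*{Step 2: A stationary covariance}
If this fails for every $\delta_0$, there are $\delta_n$-close solutions and compact time intervals with $\delta_n\to0$ and $\kappa_n:=\int\cN_0\,ds\gg\delta_n^2$. The forms
$$\cK_n(g,g')=\kappa_n^{-1}\int\jb{\eta_n,g}\jb{\eta_n,g'}\,ds$$
are uniformly bounded on $\jb y^{-1}L^2$ by \eqref{eq:kato}. So a subsequence converges pointwise to a form $\cK\ge0$.

Let $g_1,\dots,g_J$ be Schwartz functions that are orthonormal in $H^{-1/2}$. By \eqref{eq:kato}, we have $\sum_j\cK(\zeta_Ag_j,\zeta_Ag_j)\le C$. Letting $A\to\infty$, we see that $\cK$ is given by a compact operator $\cK:H^{-1/2}\to H^{1/2}$.

Multiplication by $\jb y^{-5/4}/\zeta_{A_0}$ is compact from $H^{1/2}$ to $L^2$. So for every $\tau>0$ there are finitely many $g_j\in\jb y^{-1}L^2$ with $\cN_0\le\sum_j\jb{\eta,g_j}^2+\tau\|\zeta_{A_0}\eta\|^2_{H^{1/2}}$. With \eqref{eq:kato}, this shows that $\cK\ne0$.

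Clearly $\cK\Lambda Q=\cK Q'=0$. Finally, we integrate $\frac d{ds}(\jb{\eta_n,g}\jb{\eta_n,g'})$, use \eqref{eq:weak}, and divide by $\kappa_n$. By density, we obtain
\begin{equation}\label{eq:stat}
\cK(L\partial_y\Pi g,g')+\cK(g,L\partial_y\Pi g')=0\qquad\text{for }g,g'\in H^{3/2}.
\end{equation}

\subsubsection*{Step 3: An eigenfunction}
We first note that
\begin{equation}\label{eq:zero}
\phi\in L^2,\quad\phi\perp\Lambda Q,Q',\quad\partial_yL\phi=c_1\Lambda Q+c_2Q'\quad\Longrightarrow\quad\phi=0 .
\end{equation}
Indeed, $\widehat{L\phi}\in L^2_{\rm loc}$ and $\int\Lambda Q=-c_Q/2\neq0$ force $c_1=0$. Then $L\phi=c_2Q$, and so $\phi\in\mathrm{span}\{\Lambda Q,Q'\}$ by nondegeneracy. Taking $g=Q$ in \eqref{eq:stat} and applying \eqref{eq:zero} to $\phi=\cK Q$, we find that $\cK Q=0$.

By \eqref{eq:coer}, the space $\cH=H^{1/2}\cap\{Q,\Lambda Q,Q'\}^\perp$ is a Hilbert space with the inner product $\jb{g,Lg'}$. The operator $\cK L$ is compact, self-adjoint and nonzero on $\cH$. The operator $\cA=\Pi\partial_yL$ maps $\cH\cap H^\infty$ into itself. It is skew-symmetric, since $Lg'\perp\Lambda Q,Q'$ for $g'\in\cH$.

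If $\cA^*g=cg$ for some complex $c$, then $L(\partial_yLg+cg)\in\mathrm{span}\{Q,\Lambda Q,Q'\}$, and hence $g\in H^\infty$. Therefore $\cA$ is essentially skew-adjoint, and the eigenvectors of its closure are smooth.

Applying \eqref{eq:stat} to $Lg$ and $Lg'$ shows that $\cK L$ commutes with the closure of $\cA$. A finite-dimensional eigenspace of $\cK L$ thus contains a complex-valued $g\ne0$ with
$$\partial_yLg=i\omega g+c_1\Lambda Q+c_2Q',\qquad\omega\in\R .$$
By \eqref{eq:zero}, $\omega\ne0$. Since $\partial_yL\Lambda Q=-Q'$ and $LQ'=0$, we can add a combination of $\Lambda Q$ and $Q'$ to $g$ and obtain an eigenfunction of $\partial_yL$ with eigenvalue $i\omega$. This contradicts Theorem \ref{thm:spec}.
\end{proof}

\section{The Blowup Law}\label{sec:law}

\subsection{Admissible Times}
We follow the solution through a sequence of steps, in each of which $\sigma$ drops by a fixed factor.

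\begin{definition}\label{def:adm}
A time $t$ is {\bf $K$-admissible} for a $\delta_0$-close solution if the following holds at this time.
\begin{itemize}
\item[(A1)] $\|u_{xx}\|_{L^2(x>z+\sigma^{21/20})}\le\sigma^{-5/4}$.
\item[(A2)] The number $a(t):=-u(t,z+\sigma)$ lies in $[\frac12,2]$.
\item[(A3)] $|B|+\|\Dh\eta\|^2+\int\jb{(x-z)/\sigma}^{-4}\eps^2\,dx\le K\sigma$.
\end{itemize}
\end{definition}

\begin{prop}\label{prop:step}
Fix $K\ge1$ and $0<\vartheta\le\frac12$. Let $u_n$ be $\delta_0$-close solutions with $K$-admissible times $t_n$. Suppose that
$$h_n:=\sigma(t_n)\to0,\qquad a(t_n)\to a,\qquad\int_{t\ge t_n}\cN\,ds\to0 .$$
Then, for large $n$, there is a first time $t_n'>t_n$ with $\sigma(t_n')=\vartheta h_n$, and the following holds.
\begin{itemize}
\item[(i)] On $[t_n,t_n']$, we have $\sigma\le2h_n$, $z-z(t_n)\le2c_Qh_n$ and $\|\Dh\eta\|^2+\cN\le C_Kh_n$.
\item[(ii)] Regard $\sigma/h_n$ as a function of $Z=(z-z(t_n))/h_n$. Along a subsequence, it converges uniformly to a Lipschitz function $\Sigma$ with
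$$\frac{2a}{c_Q}\le-\Sigma'\le\frac{2a}{c_Q}+C_K\Sigma .$$
\item[(iii)] At time $t_n'$, condition (A1) holds, and (A3) holds with the constant $K_0+C_K\vartheta$. Moreover $|a(t_n')-a(t_n)|\le h_n^{1/20}$.
\end{itemize}
Here $K_0$ is an absolute constant, and $C_K$ depends only on $K$.
\end{prop}

The proof occupies the next three subsections. We drop the index $n$ where possible, and we write $X=(x-z(t_n))/h$. The symbol $o(\cdot)$ refers to $n\to\infty$. Constants in error terms may depend on $K$ and $\vartheta$.

We let the solution run until $\sigma=\vartheta h$, or $\sigma=2h$, or $Z=2c_Q$. We call this time interval the {\em step}. Since $dz=(1+\mu_2)\lambda\,ds$, the step has length $O(h^3)$ in $t$ and $O(1/h)$ in $s$. In particular,
\begin{equation}\label{eq:Nint}
\int\cN\,ds=o(1),\qquad\int\cN^{1/2}\,ds=o(h^{-1/2}).
\end{equation}

Let $f$ be the extension to $\R$, by higher order reflection, of the restriction of $u(t_n)$ to $\{X>h^{1/20}\}$. By (A1), we have $\|f\|\lesssim1$ and $\|f''\|\lesssim h^{-5/4}$. By interpolation and (A2),
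\begin{equation}\label{eq:f}
\|f\|_\infty\lesssim h^{-5/16},\qquad\|f'\|_\infty\lesssim h^{-15/16},\qquad f=-a(t_n)+O(h^{1/16}\jb X).
\end{equation}
We put $v=\eps-f$ and $\widetilde B=\jb{v,S}$. By \eqref{eq:f},
\begin{equation}\label{eq:Bt}
\widetilde B=B+c_Qa\sigma+o(h).
\end{equation}

A {\em weight} is a bounded, nondecreasing function $\phi\ge0$ of $X$ whose first three derivatives are $O(\jb X^{-5})$. Fix a weight $\phi_0\approx\jb{\min(X,0)}^{-4}$ with $\phi_0=1$ for $X\ge-2$. At time $t_n$ we have $v=-S$ for $X>h^{1/20}$, where $S$ has mass $o(h)$. So (A3) gives
\begin{equation}\label{eq:init}
\int\phi_0v^2\,dx\lesssim Kh\quad\text{and}\quad\int_{X>h^{1/20}}v^2\,dx=o(h)\qquad\text{at time }t_n .
\end{equation}

Suppose that a weight $\phi$ equals $1$ for $|x-z|\le\sigma$. Since $\|\chi\eps\|^2\le\|\chi v\|^2+C\sqrt\sigma\|\chi\eps\|$, Lemma \ref{lem:coer} gives, with an absolute constant,
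\begin{equation}\label{eq:coer2}
\|\Dh\eta\|^2+|B|+\int\phi v^2\,dx\lesssim\Big(2B+\int\phi v^2\,dx\Big)_++\sigma .
\end{equation}

\subsection{Three Balance Laws}
Write $[g]=\sigma^{-1}g(y)$. Then $\eps$, and hence also $v$, has the time derivative
\begin{equation}\label{eq:eps}
\eps_t=\partial_x(D\eps-u^3+S^3)+\lambda^{-2}[\mu_1\Lambda Q+\mu_2Q'] .
\end{equation}

\begin{lemma}{\bf (Mass).}\label{lem:mass}
Throughout the step, we have
\begin{equation}\label{eq:apriori}
\|\Dh\eta\|^2+|B|+\int\phi_0v^2\,dx\le C_Kh .
\end{equation}
Moreover, for every weight $\phi$ and uniformly on the step,
\begin{equation}\label{eq:mass}
\Big[\int\phi v^2\,dx+2\phi(Z)\widetilde B\Big]_{t_n}^{t}\le2\int_0^Z\phi'\,\widetilde B\,dZ+o(h).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove \eqref{eq:mass} for as long as the left side of \eqref{eq:apriori} is $O(h)$. Indeed, taking $\phi=\phi_0$ and using \eqref{eq:Bt}, \eqref{eq:init} and \eqref{eq:coer2} then gives \eqref{eq:apriori} with $C_K\lesssim K$, and a continuity argument applies.

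Under this assumption we have
$$\|\Dh v\|^2\lesssim h^{-1},\qquad\|S\|_3^3+\|f\|_3^3+\|v\|_3^3\lesssim h^{-1},\qquad\int|\eta|\jb y^{-1}dy\lesssim h^{1/2},$$
and the last bound also holds for the rescaled $v$ in place of $\eta$.

Let $\varphi=\phi-\phi(Z)$. Since $\|v\|^2+2\widetilde B=\|u-f\|^2-m$, the time derivative of the bracket in \eqref{eq:mass} is
$$2\widetilde B\,\frac d{dt}\phi(Z)+\phi(Z)\frac d{dt}\|u-f\|^2+2\int\varphi vv_t .$$
We claim that the last two terms are at most
\begin{equation}\label{eq:rate}
C\Big(\frac{\cN+h^{1/2}\cN^{1/2}}{h\lambda}+h^{-31/16}\Big).
\end{equation}
By \eqref{eq:Nint}, the integral of this over the step is $o(h)$, as required.

First, with $\tilde u=u-f$, the bounds \eqref{eq:f} give
$$\frac d{dt}\|\tilde u\|^2=2\int\tilde u\,(Df-f^3)_x-\int\big(2f_x\tilde u^3+6ff_x\tilde u^2\big)=O(h^{-31/16}).$$

Next, we insert \eqref{eq:eps} into $2\int\varphi vv_t$. By \eqref{eq:B1}, the dispersive term contributes at most
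$$Ch^{-2}\int\jb X^{-2}v^2\,dx+C\|f''\|\lesssim h^{-3/2}.$$
Since $|\varphi|\lesssim\lambda|y|/h$, the terms with $\mu_1,\mu_2$ are $O(h^{1/2}\cN^{1/2}/h\lambda)$.

With $P=S+f$, the nonlinear term equals
$$\int\phi_x\Big(3P^2v^2+4Pv^3+\frac32v^4\Big)-\int\varphi\,(6PP_xv^2+2P_xv^3)-2\int\varphi v\,(P^3-S^3)_x .$$
The terms containing $f_x$ are $O(h^{-31/16})$ by H\"older's inequality. Since $|\varphi S_x|\lesssim S/h$, the other terms are bounded by a constant times
$$\frac1h\int\Big(S^2(v^2+f^2)+S|v|^3+f^2v^2+\jb X^{-4}v^4\Big).$$
Using $|v|\le|\eps|+|f|$, we bound the first three integrands by $C(\cN/\lambda+h^{-5/8})$ after integration. Finally, $\|v\|_4^2\lesssim h^{-1/2}$ and $\|\jb X^{-2}v\|_4^2\lesssim1$, so the last integral is $O(h^{-1/2})$. This proves \eqref{eq:rate}.
\end{proof}

By \eqref{eq:apriori}, we have $\cN\le C_Kh$ and $\mu_2=o(1)$ on the step. We also apply \eqref{eq:mass} to finitely many weights that are supported ahead of the bubble. With \eqref{eq:init}, this gives, for every $\kappa>0$ and uniformly on the step,
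\begin{equation}\label{eq:ahead}
\int_{X>Z+\kappa}v^2\,dx=o(h).
\end{equation}

\begin{lemma}{\bf (Mean).}\label{lem:mean}
Let $\phi\in C_0^\infty(\R)$ be a function of $X$. Uniformly on the step,
$$\Big[\int\phi u\,dx\Big]_{t_n}^t=c_Q\int_0^Z\phi'\sigma\,dZ+o(h).$$
\end{lemma}

\begin{proof}
We have $\frac d{dt}\int\phi u=-\jb{D\phi_x,u}+\int\phi_xu^3$. The first term is $O(h^{-3/2})$. Since $\|\eta\|_3=o(1)$, the second is $(c_Q\phi'(Z)+o(1))/(\sigma h)$. It remains to use $dt=(1+o(1))\sigma^2h\,dZ$.
\end{proof}

\begin{lemma}{\bf (Scale).}\label{lem:scale}
Uniformly on the step,
$$\frac\sigma h=1-\frac{2a}{c_Q}Z-\frac4{c_Q^2}\int_0^Z\frac B\sigma\,dZ+o(1).$$
\end{lemma}

\begin{proof}
Let $\Phi(y)=\int_{-\infty}^y\Lambda Q$. Then $\Phi=O(1/|y|)$ at $-\infty$ and $\Phi(+\infty)=-c_Q/2$. Let $\chi$ be a smooth function of $X$ that equals $1$ for $X\le2c_Q+1$ and $0$ for $X\ge2c_Q+2$. Put $J=\int\eps\,\Phi(y)\chi\,dx$. By \eqref{eq:eps},
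\begin{align*}
\sigma^{-1}J_s={}&-\jb{D\eta-(Q+\eta)^3+Q^3,(\chi\Phi)_y}-\jb{\eta,(1+\mu_2+\mu_1y)\chi\Lambda Q}\\
&+\jb{\mu_1\Lambda Q+\mu_2Q',\chi\Phi}.
\end{align*}
We have $L\Lambda Q=-Q$, $\jb{\Lambda Q,\Phi}=c_Q^2/8$ and $\jb{Q',\Phi}=0$. The cutoff acts where $y\gtrsim1/h$, so that
$$\|(1-\chi)\Lambda Q\|_{H^1}+\|D(\Phi\chi_y)\|+\int|\chi_y||\eta|^3\lesssim h^{3/2}.$$
Therefore
$$\sigma^{-1}J_s=B+\tfrac18c_Q^2\mu_1+O\big(\cN+h^{1/2}\cN^{1/2}+h^{3/2}\big).$$
Since $\sigma\mu_1=2\sigma_s$, it follows from \eqref{eq:Nint} that
$$\big[J-\tfrac14c_Q^2\sigma\big]_{t_n}^t=h\int_0^Z\frac B\sigma\,dZ+o(h).$$

It remains to evaluate $J$. Fix $\kappa>0$. The region $X<Z-\kappa$ contributes $O(\lambda(\kappa h)^{-1/2})=o(h)$. The region $|X-Z|\le\kappa$ contributes $O(\sqrt\kappa\,h)$, by \eqref{eq:apriori}. In the remaining region we use \eqref{eq:f} and \eqref{eq:ahead}. As $\kappa$ is arbitrary, we get $J=\frac12c_Qah\int_Z^\infty\chi\,dX+o(h)$, and the lemma follows.
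\end{proof}

\subsection{The Limit Problem}
By \eqref{eq:apriori} and Lemma \ref{lem:scale}, we may pass to a subsequence such that the final value of $Z$ tends to some $Z_1>0$, $\sigma/h\to\Sigma$ uniformly, and $B/h\to\cB$ weakly-$*$ in $L^\infty(0,Z_1)$. Then $\Sigma(0)=1$, $\cB\le C_K$, and
\begin{equation}\label{eq:Sigma}
\Sigma'=-\frac{2a}{c_Q}-\frac4{c_Q^2}\frac\cB\Sigma .
\end{equation}
Since $B\ge-C\cN$ and $h^{-1}\int\cN\,dZ\lesssim\int\cN\,ds=o(1)$, we have $\cB\ge0$. Thus $\Sigma'\le-1/c_Q$. For large $n$, the step therefore ends because $\sigma=\vartheta h$. This proves part (i) of Proposition \ref{prop:step}.

Let $0<Z'<Z''<Z_1$, and consider the time at which $Z=Z''$. By Lemma \ref{lem:mean}, the function $v$, regarded as a function of $X$, converges weakly in $L^2(0,Z'')$ to $-c_Q\Sigma'$. We apply \eqref{eq:mass} with a weight that rises from $0$ to $1$ on $[Z',Z'+\kappa]$. The terms at time $t_n$ are $o(h)$ by \eqref{eq:init}. We use weak lower semicontinuity, then Fatou's lemma in $Z''$, and then let $\kappa\to0$. With $\widetilde\cB=\cB+c_Qa\Sigma$, we obtain
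$$2\widetilde\cB(Z'')+c_Q^2\int_{Z'}^{Z''}(\Sigma')^2\le2\widetilde\cB(Z')\qquad\text{for a.\,e. }Z'<Z''.$$
So $\cB$ has bounded variation. By \eqref{eq:Sigma}, we have in the sense of measures
$$\cB'\le-\Big(\frac12c_Q^2\Sigma'+c_Qa\Big)\Sigma'=2\cB\,\frac{\Sigma'}\Sigma .$$
Hence $\cB/\Sigma^2$ is nonincreasing, and
\begin{equation}\label{eq:Bbound}
0\le\cB\le C_K\Sigma^2 .
\end{equation}
With \eqref{eq:Sigma}, this proves part (ii).

We now verify (A3) at time $t_n'$. Let $d=\vartheta+Z_1-Z$. By (ii), we have $Z_1\ge1/C_K$ and $\Sigma\le Cd+C_Kd^2$. By \eqref{eq:Bbound}, also $\widetilde\cB\le Cd+C_Kd^2$, where $C$ is absolute.

Let $\phi=\phi_0((x-z(t_n'))/\vartheta h)$. These are weights with bounds independent of $n$. The terms at time $t_n$ in \eqref{eq:mass} are at most $C_K\vartheta^4h+o(h)$. Moreover, $\int_0^{Z_1}\phi'd^{\,j}\,dZ\le C\vartheta^j+o(1)$ for $j=1,2$. Hence, at time $t_n'$,
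$$2B+\int\phi v^2\,dx\le\big(C\vartheta+C_K\vartheta^2+o(1)\big)h .$$
By \eqref{eq:coer2} and \eqref{eq:f}, this gives (A3) with the constant $K_0+C_K\vartheta$.

\subsection{Regularity Ahead of the Bubble}
It remains to prove (A1) at time $t_n'$ and the bound on $a(t_n')-a(t_n)$. We use a one-sided $H^2$-estimate, in the spirit of the propagation of regularity in \cite{IsLiPo}.

Let $\rho=(\vartheta h)^{21/20}$, $x_0=z(t_n')+\rho/2$ and $\ell_j=2^{-j}\rho$. Choose a smooth $\zeta$ that is positive on $(1,4)$ and zero elsewhere, with $\int\zeta^2=1$. For $j\ge3$, put
$$\zeta_j=\ell_j^{-1/2}\zeta\Big(\frac{x-x_0}{\ell_j}\Big),\qquad\psi_j=\int_{-\infty}^x\zeta_j^2,\qquad c_j=2^{-13j/2},\qquad\Psi=\sum_{j\ge3}c_j\psi_j .$$
The function $\Psi$ vanishes for $x\le x_0$, and it equals a constant $\Psi_\infty$ for $x\ge z(t_n')+\rho$. Let $g=u_{xx}$, $\mathcal I=\int\Psi g^2$ and $\mathcal D_j=\|\Dh(\zeta_jg)\|^2$. Then $\mathcal I(t_n)\le\Psi_\infty h^{-5/2}$ by (A1). By \eqref{eq:B3},
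\begin{equation}\label{eq:H2}
\begin{split}
\mathcal I_t+2\sum c_j\mathcal D_j\le{}&C\sum c_j\ell_j^{-7}\Big(\int|u|\Big\langle\frac{x-x_0}{\ell_j}\Big\rangle^{-3}dx\Big)^2\\
&+\int\big(3\Psi'u^2g^2+3\Psi'u_x^4-30\Psi uu_xg^2\big).
\end{split}
\end{equation}
For a single $\psi_j$, the nonlinear terms are $O(\ell_j^{-1}\|u\|_{H^2}^4)$. Hence the integrated form of \eqref{eq:H2} extends from smooth solutions to $H^2$-solutions, and $\sum c_j\int\mathcal D_j\,dt<\infty$.

During the step, we have $\int\jb X^{-4}\eps^2dx\lesssim h$ and $x_0-z\ge\rho/2$. So the squared integral in \eqref{eq:H2} is $O(\ell_jh^2/\rho)$. The first term on the right is therefore $O(h^2\rho^{-7})$, and its time integral is $O(h^{-47/20})=o(h^{-5/2})$.

For the nonlinear terms, we assume that $\mathcal I\le2\Psi_\infty h^{-5/2}$. On the half-line $x>x_0$, we have $\|u\|_{H^{1/2}}\lesssim h^{-1/2}$ and $\|u\|_4\lesssim h^{-1/4}$ by \eqref{eq:apriori}. On the half-line $x>x_0+\ell_j$, interpolation then gives
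$$\|g\|\lesssim h^{-5/4}2^{13j/4},\qquad\|u_x\|\lesssim h^{-3/4}2^{13j/12},\qquad\|u\|_\infty\lesssim h^{-5/12}2^{13j/36}.$$
Since $\ell_j\le2^{-j}h$, it follows that on this half-line, uniformly in $j$,
\begin{equation}\label{eq:small}
\ell_j\|u\|_\infty^2+\ell_j^{3/2}\|uu_x\|\lesssim h^{1/6}.
\end{equation}

The intervals $I_j=x_0+[\frac32\ell_j,3\ell_j]$ cover $(x_0,x_0+3\ell_3]$. On $I_j$ we have $\Psi\lesssim c_j$, $\Psi'\lesssim c_j/\ell_j$ and $\zeta_j^2\gtrsim1/\ell_j$. We use the inequalities
$$\|\zeta_jg\|^2\lesssim\ell_j\mathcal D_j,\qquad\|\zeta_jg\|_4^2\lesssim\ell_j^{1/2}\mathcal D_j,$$
$$\int_{I_j}u_x^4\lesssim\|u\|^2_{L^\infty(I_j)}\int_{I_j}g^2+\ell_j^{-5}\Big(\int_{I_j}u^2\Big)^2,$$
together with $\int_{I_j}u^2\lesssim h$ and \eqref{eq:small}. They show that $I_j$ contributes at most $Cc_j(h^{1/6}\mathcal D_j+h^2\ell_j^{-6})$ to the last integral in \eqref{eq:H2}. The first part is absorbed by the left side, and the second part sums to $O(h^2\rho^{-6})$.

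The region $x>x_0+3\ell_3$ contributes at most
$$C\big(\rho^{-1}\|u\|_\infty^2+\|uu_x\|_\infty\big)h^{-5/2}\lesssim h^{-2}h^{-5/2}.$$
Integrating in time, we obtain $\mathcal I\le(1+o(1))\Psi_\infty h^{-5/2}$. By continuity, this holds on the whole step. Since $\vartheta\le\frac12$, it implies (A1) at time $t_n'$.

Finally, let $\phi$ be a bump function of $X$ with integral $1$ and support in $(2c_Q+1,2c_Q+2)$. As in \eqref{eq:f}, condition (A1) gives $h^{-1}\int\phi u\,dx=-a(t)+O(h^{1/16})$ at $t=t_n$ and at $t=t_n'$. On the other hand, $\frac d{dt}\int\phi u\,dx=O(h^{-3/2})$, because $\int|u|^3\lesssim h^{-1/2}$ on the support of $\phi$. Thus $a(t_n')-a(t_n)=O(h^{1/16})$. The proof of Proposition \ref{prop:step} is complete. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection*{Step 1: The data}
Let $u_0$ be as in \eqref{eq:data}. Then $hu_0(h^2y)=Q+\eta_0$, where
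$$\eta_0=\frac{2c_Qh}{m}Q+hf_0(h^2y).$$
As $h\to0$ with $M$ fixed, we have $\|\eta_0\|_{H^2}=\|f_0\|+o(1)$ and
$$h^2E(u_0)=-\jb{\eta_0,Q}+O(h^2)=-c_Q(2+f_0(0))h+o(h)<0 .$$
So the solution is $\delta$-close, with $\delta$ as small as we wish if $\delta_*$ and $h$ are small.

The orthogonality conditions give $\lambda(0)=h^2(1+O(h))$ and $z(0)=O(h^3)$. We have $\|S_{xx}\|_{L^2(x>z+\sigma^{21/20})}\lesssim h^{-27/40}$ and $a(0)=-f_0(0)+o(1)$. For $h<h_*(M)$, the time $0$ is therefore $K$-admissible with an absolute constant $K\ge K_0+1$.

The functions \eqref{eq:data} and their rescalings form an open set $\mathcal O\subset H^2(\R)$. Since $\|f_0\|$ can be arbitrarily small, we have $Q\in\overline{\mathcal O}$. The conclusions of the theorem are invariant under scaling, so it suffices to treat \eqref{eq:data}.

\subsubsection*{Step 2: Iteration}
Fix $\vartheta\le\frac12$ with $C_K\vartheta\le1$. Arguing by contradiction, we see that parts (i) and (iii) of Proposition \ref{prop:step} hold after every $K$-admissible time at which $\sigma$ and $\int\cN\,ds$ are smaller than an absolute constant. By Theorem \ref{thm:led}, the second condition holds if $\delta_*$ and $h$ are small.

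We thus obtain $K$-admissible times $0=t_0<t_1<\cdots$ with $h_j:=\sigma(t_j)=\vartheta^jh_0$. Condition (A2) persists, and $a(t_j)$ converges to some $a\in[\frac12,2]$, because $\sum h_j^{1/20}$ is small.

Since $t_{j+1}-t_j\lesssim h_j^3$, the times $t_j$ converge to some $T<\infty$. By Proposition \ref{prop:step}(i), the position $z(t)$ converges to some $x_*\in\R$. For $t<t'<T$ we have
\begin{equation}\label{eq:crude}
x_*-z(t)\lesssim\sigma(t),\qquad\sigma(t')\lesssim\sigma(t),\qquad\|\Dh\eta(t)\|^2+\cN(t)\lesssim\sigma(t).
\end{equation}
This proves (i) and shows that $T$ is the blowup time.

\subsubsection*{Step 3: The rate}
By Theorem \ref{thm:led}, we have $\int_{t\ge t_j}\cN\,ds\to0$. So Proposition \ref{prop:step} applies to $u$ and the times $t_j$, with any fixed ratio in place of $\vartheta$.

Fix a small $\kappa>0$. For $t$ close to $T$, choose $j$ such that $t_j<t$ and $\sigma(t)/h_j\in[\vartheta\kappa,\kappa]$. We use the proposition with the ratio $\kappa^2$. By \eqref{eq:crude}, the time $t$ belongs to this step, and $x_*-z\lesssim\kappa^2h_j$ at its end. In between, we have $\Sigma'=-2a/c_Q+O(\kappa)$. Therefore
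$$\frac{x_*-z(t)}{\sigma(t)}=\frac{c_Q}{2a}+O(\kappa)+o(1)\qquad\text{as }t\to T .$$
As $\kappa$ is arbitrary, $\sigma\sim\frac{2a}{c_Q}(x_*-z)$. Since $dt=(1+o(1))\sigma^2dz$, we get $T-t\sim\frac{c_Q}{6a}\sigma^3$. This proves (ii).

\subsubsection*{Step 4: The residue}
For $\phi\in C_0^\infty(\R)$, we have $|\frac d{dt}\int\phi u|\lesssim1+\|u\|_3^3\lesssim\sigma^{-1}$, which is integrable in time. So $u(t)$ has a weak limit $u^*$ in $L^2(\R)$.

Let $\phi_r=\phi((x-x_*)/r)$. Choose $j$ such that $h_j\approx r$ and $z(t_j)+h_j$ lies to the left of the support of $\phi_r$. By \eqref{eq:f}, we have $u(t_j)=-a+o(1)$ on this support as $r\to0$. The computation in Lemma \ref{lem:mean}, on the interval $[t_j,T)$, gives
$$\int\phi_r(u^*-u(t_j))=c_Q\int_{z<x_*}\phi_r'(z)\,\sigma\,dz+o(r)=2a\int_{x<x_*}\phi_r+o(r).$$
This is (iii), and the proof of Theorem \ref{thm:main} is complete. \hfill$\blacksquare$

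\begin{appendix}

\section{The Ground State in the Complex Plane}\label{app:Q}

In this section we prove Proposition \ref{prop:Q}. Here $z=x+iy$ denotes a complex variable. Testing \eqref{eq:GN} with $(1+x^2)^{-1}$ gives
\begin{equation}\label{eq:m}
m\le4\pi/5 .
\end{equation}

\subsubsection*{Step 1: Analytic continuation}
Let $U$ be the Poisson extension of $Q$. Then $G=U_y+iU_x$ is bounded and holomorphic in the upper half-plane, and $U_x<0$ for $x>0$. On the real line, \eqref{eq:Q} says that $iQ'=Q^3-Q+G$. For each $x$, we solve
\begin{equation}\label{eq:ode}
\cQ_y=\cQ^3-\cQ+G,\qquad\cQ(x,0)=Q(x).
\end{equation}
The function $\cQ_y-i\cQ_x$ vanishes at $y=0$ and solves a linear homogeneous equation in $y$. So $\cQ$ is holomorphic wherever it exists.

Write $\cQ=-\rho-iI$. Then
\begin{equation}\label{eq:system}
I_y=(3\rho^2-I^2-1)I-U_x,\qquad\rho_y=-U_y-(1+3I^2-\rho^2)\rho .
\end{equation}
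For $x>0$ and $y>0$, this gives $I>0$. With $n=(1+|\cQ|^2)^{1/2}$, we have
$$(\log n)_y\le\rho^2-I^2+C,\qquad(\log(I/n))_y\ge2\rho^2-C .$$
Since $I\le n$, the integral $\int\rho^2dy$ stays finite on bounded intervals, and so does $n$. Hence $\cQ$ exists on the whole first quadrant, and $\mathrm{Im}\,\cQ<0$ there.

By reflection and the Herglotz representation theorem, $\cQ$ is a Stieltjes function of $z^2$. That is, $\cQ(z)=\int(z^2+t^2)^{-1}d\mathfrak n(t)$ for a measure $\mathfrak n\ge0$ on $[0,\infty)$.

\subsubsection*{Step 2: The branch cut}
For $x=0$, equation \eqref{eq:ode} is real. Let $[0,b)$ be its maximal interval of existence. Then $\mathfrak n$ is supported in $[b,\infty)$. So $b<\infty$, and $\cQ(iy)\to+\infty$ as $y\to b$.

The function $P=1/\cQ$ satisfies $dz/dP=-iP/(1-P^2+GP^3)$, which is a regular equation near $P=0$. Hence $z-ib=-\frac i2P^2+O(P^4)$, and
\begin{equation}\label{eq:pole}
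\cQ^2=\frac1{2i(z-ib)}+O(1)\qquad\text{near }ib .
\end{equation}
Let $I(\tau)$ and $\rho(\tau)$ denote the boundary values from the right at $z=i(b+\tau)$. As $\tau\to0$, we have $I=(2\tau)^{-1/2}(1+O(\tau))$ and $\rho=O(\tau^{1/2})$. By the argument of Step 1, these functions exist for all $\tau>0$, and $I>0$. They satisfy
\begin{equation}\label{eq:cut}
I'=-pI,\qquad p:=1+I^2-3\rho^2,\qquad\rho'=\gamma-(1+3I^2-\rho^2)\rho,
\end{equation}
where $\gamma(\tau)=-U_y(0,b+\tau)$. The Stieltjes inversion formula gives
\begin{equation}\label{eq:rep}
\cQ(z)=\frac2\pi\int_b^\infty\frac{t\,I(t-b)}{z^2+t^2}\,dt,\qquad q(\xi)=2e^{-b|\xi|}\int_0^\infty e^{-|\xi|\tau}I\,d\tau,
\end{equation}
and therefore
$$\gamma(\tau)=\frac2\pi\int_0^\infty\frac{I(\tau')}{(2b+\tau+\tau')^2}\,d\tau'>0 .$$
It follows from \eqref{eq:cut} that $\rho>0$.

\subsubsection*{Step 3: Lower bounds for $I$, $b$ and $p$}
Since $(I^{-2})'\le2+2I^{-2}$, we have $I\ge I_0:=(e^{2\tau}-1)^{-1/2}$. Watson's inequality \cite{Wa} states that $\Gamma(x+1)/\Gamma(x+\frac12)\le(x+1/\pi)^{1/2}$ for $x\ge0$. Thus
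\begin{equation}\label{eq:I0}
2\int_0^\infty e^{-\xi\tau}I_0\,d\tau=\sqrt\pi\,\frac{\Gamma(\frac{\xi+1}2)}{\Gamma(\frac\xi2+1)}\ge\Big(\frac{2\pi}{\xi+2/\pi}\Big)^{1/2}.
\end{equation}
Using $\|\Dh Q\|^2=m$, we obtain
\begin{equation}\label{eq:mb}
\Big(1+\frac2\pi\Big)m=\frac1\pi\int_0^\infty\Big(\xi+\frac2\pi\Big)q^2\,d\xi\ge\frac1b .
\end{equation}
With \eqref{eq:m}, this gives $b\ge0.243$.

Next, the Cauchy--Schwarz inequality and \eqref{eq:m} yield
$$\gamma=\frac1\pi\int_0^\infty\xi q\,e^{-(b+\tau)\xi}\,d\xi\le\frac{\sqrt{m/\pi}}{2(b+\tau)}\le\frac1{\sqrt5\,(\tau+0.24)} .$$
We claim that $\rho^2<1/12$. Since $1+3I_0^2=\frac32\coth\tau-\frac12$, we have $\rho'<0$ at any point with $\rho^2=1/12$, provided that
$$(\tau+0.24)\Big(\frac32\coth\tau-\frac7{12}\Big)>1.55>\sqrt{12/5}.$$
For $\tau\ge\frac32$, this follows from $\coth\tau>1$. For $\tau\le\frac32$, we use $\coth\tau\ge1/\tau+\tau/4$ and $1/\tau\ge2-\tau$. The left side is then at least $2.08-0.854\tau+0.375\tau^2>1.59$. This proves the claim, and so
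\begin{equation}\label{eq:p}
p\ge\frac34+I_0^2\ge\frac1{2\tau}+\frac14 .
\end{equation}

\subsubsection*{Step 4: An upper bound for $p$}
Let $H=\rho'+p\rho=\gamma-2\rho(I^2+\rho^2)$. By \eqref{eq:cut},
$$H'+(3p+2I^2+6\rho^2)H=\gamma'+3p\gamma .$$
The right side is positive, since $-\gamma'/\gamma\le2/(\tau+2b)<3p$ by \eqref{eq:p}. The integrating factor behaves like $\tau^{5/2}$ at $0$, while $H=O(\tau^{-1/2})$. Hence $H>0$.

Now $Y=p-1$ and $Y_0=I_0^2$ satisfy
$$Y'=-2(1+Y)Y-6\rho H,\qquad Y_0'=-2(1+Y_0)Y_0 ,$$
and $Y-Y_0$ is bounded near $0$. The same argument gives $Y\le Y_0$. In other words, $I/I_0$ is nondecreasing.

\subsubsection*{Step 5: Proof of (ii)}
Let $\mathbb E$ denote the expectation for the probability density proportional to $e^{-\xi\tau}I(\tau)$. Then $\theta=\mathbb E\tau$ and $-\theta'=\mathbb E\tau^2-\theta^2\ge0$. The function $(1+|\xi|)q=\widehat{Q^3}$ is even and $C^1$, so $\theta(0)=1-b$.

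By Step 4, $\theta$ is at least the corresponding mean for $I_0$. We compute this mean from the formula in \eqref{eq:I0} and apply Jensen's inequality:
$$\theta\ge\int_0^1\frac{v^\xi}{1+v}\,dv\ge\frac{\xi+2}{(\xi+1)(2\xi+3)}\ge\frac1{2\xi+3/2}.$$
At $\xi=0$, the first inequality gives $b\le1-\log2<0.307$.

Let $w=\tau(p+\xi)-\frac12$. An integration by parts gives $\mathbb E(w\tau^j)=(j+\frac12)\mathbb E\tau^j$, and \eqref{eq:p} gives $w\ge(\xi+\frac14)\tau$. Taking $j=0,1$, and also applying the Cauchy--Schwarz inequality with the weight $w$, we find
$$\theta\le\frac1{2\xi+1/2},\qquad\frac95\theta^2\le\mathbb E\tau^2\le\frac{3\theta}{2\xi+1/2}.$$
Consequently,
$$-\frac{\xi\theta'}\theta\le\frac{3\xi}{2\xi+1/2}-\frac\xi{2\xi+3/2}\le1,$$
so $\xi\theta$ is increasing.

Integrating the two bounds on $\theta=-r'/r$ gives $(1+4\xi)^{-1}\le r^2\le(1+\frac43\xi)^{-1}$. Hence $\frac23r^2\le\theta\le2r^2$. Integrating $-\theta'\ge\frac45\theta^2$ gives $\theta\le(1-b)r^{4/5}$. Therefore $\theta^6\le2(0.757)^5r^6\le(0.9\,r)^6$.

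\subsubsection*{Step 6: Proof of (i)}
Consider $b/(z^2+b^2)-\cQ(z)^2$ in the first quadrant. It is bounded, by \eqref{eq:pole}, \eqref{eq:rep} and the exponential decay of $I$ and $I'$. Its imaginary part equals $-2\rho I<0$ on the cut and vanishes on the rest of the boundary. By the maximum principle, its imaginary part is nonpositive in the quadrant. It tends to $0$ along the real axis, so it is a Stieltjes function of $z^2$. Thus
$$Q(x)^2=\frac b{x^2+b^2}-\frac4\pi\int_b^\infty\frac{t\,(\rho I)(t-b)}{x^2+t^2}\,dt .$$
Taking the Fourier transform gives the formula for $k$, with $d\nu=\frac6\pi(\rho I)(t-b)\,dt$. Since $k(0)=3m/2\pi$, we have $\int d\nu=\frac32(1-m/\pi)$. The bound on $\int d\nu$ now follows from \eqref{eq:mb}. \hfill$\blacksquare$

\section{Commutator Identities}\label{app:comm}

Let $w$ be smooth and bounded, with $w'$ and its derivatives decaying, and let
$$\cT_w(g)=-2\int wg\,\partial_xDg=\jb{g,[\partial_xD,w]g}.$$
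The operator $D$ has the kernel $-\pi^{-1}(x-x')^{-2}$. So the commutator has the kernel
$$-\frac2\pi\frac{\Delta_w(x,x')}{(x-x')^2},\qquad\text{where }\Delta_w(x,x')=\frac{w(x)-w(x')}{x-x'},$$
and it maps the constant $1$ to $Dw'$. This gives
\begin{equation}\label{eq:B1}
\cT_w(g)=\frac1\pi\iint\Delta_w(x,x')\frac{(g(x)-g(x'))^2}{(x-x')^2}+\int g^2Dw' .
\end{equation}
In the same way, for a smooth bounded function $\zeta$,
\begin{equation}\label{eq:B2}
2\|\Dh(\zeta g)\|^2=\frac1\pi\iint\zeta(x)\zeta(x')\frac{(g(x)-g(x'))^2}{(x-x')^2}+2\int g^2\,\zeta D\zeta .
\end{equation}

Now suppose that $w'=\zeta^2$ with $\zeta\in C_0^\infty(\R)$. Then the form $\cT_w(g)-2\|\Dh(\zeta g)\|^2$ has the kernel
$$R(x,x')=-\frac2\pi\,\frac{\Delta_w(x,x')-\zeta(x)\zeta(x')}{(x-x')^2}.$$
The numerator vanishes to second order on the diagonal, so $R$ is smooth. Moreover, $R$ vanishes when $x$ and $x'$ lie on the same side of the support of $\zeta$. It follows that $|\partial_x^2\partial_{x'}^2R|\lesssim\jb x^{-3}\jb{x'}^{-3}$. After rescaling, the functions $\psi_j$ and $\zeta_j$ of Section \ref{sec:law} therefore satisfy
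\begin{equation}\label{eq:B3}
\cT_{\psi_j}(u_{xx})\ge2\|\Dh(\zeta_ju_{xx})\|^2-C\ell_j^{-7}\Big(\int|u|\Big\langle\frac{x-x_0}{\ell_j}\Big\rangle^{-3}dx\Big)^2 .
\end{equation}

\end{appendix}

\end{document}
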